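\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}

\title[Polynomial bounds]{Polynomial bounds for the topology of\\collapsing Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, under a lower curvature bound and an upper diameter bound, the torsion in the homology of an Alexandrov space of volume at least $v$ is bounded by a power of $1/v$, and so is the number of simply connected homotopy types.
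For Riemannian manifolds with curvature operator bounded below, we bound the first positive eigenvalue of the Hodge Laplacian from below by a power of the volume.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our subject is a quantitative question about collapse.
Fix a dimension $n$ and a number $D>0$.
For $0<v\le1/2$, let $\mathcal A(n,D,v)$ be the class of $n$-dimensional Alexandrov spaces with curvature $\ge-1$, diameter $\le D$, and volume $\ge v$.

\begin{prob}\label{prob:main}
Determine how fast the following quantities can grow on $\mathcal A(n,D,v)$ as $v\to0$.
In particular, is each of them bounded by a power of $1/v$?
\begin{enumerate}
\item The order of the torsion subgroup of the integral homology.
\item The number of homotopy types of simply connected spaces.
\item For closed Riemannian manifolds with $|\sec|\le1$, the reciprocal of the first positive eigenvalue of the Hodge Laplacian on differential forms.
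\end{enumerate}
\end{prob}

For fixed $v$, the first two quantities are finite by the theorem of Grove-Petersen \cite{GP} for manifolds and by Perelman's stability theorem \cite{Per:alex} in general.
They are not bounded independently of $v$, as the Aloff-Wallach spaces \cite{AW} show.
The effective approach to finiteness replaces a space by a simplicial complex with at most $v^{-C}$ vertices.
There are exponentially many such complexes, and they can have exponentially large torsion and exponentially small eigenvalues.
Hence this approach gives bounds of the form $\exp(v^{-C})$.

Beyond this, the results known to us are as follows.
\begin{itemize}
\item The Betti numbers over any field are bounded independently of $v$, by Gromov \cite{G:bet} (see \cite{Y:ess} for Alexandrov spaces).
Weiss \cite{We} showed that the manifolds in question are dominated by CW complexes with a bounded number of cells.
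These results do not control the attaching maps, and so do not bound (1) or (2).
\item For (3), Colbois-Courtois \cite{CC:note} proved that a bound exists for each $v$, and that it must degenerate as $v\to0$.
Chanillo-Treves \cite{CT} stated a polynomial bound in terms of the injectivity radius, with an exponent depending only on the dimension.
The combinatorial estimate behind it was later corrected by Mantuano \cite{Ma}, and the corrected bound is exponential.
\item Polynomial estimates for small eigenvalues are known for circle bundles, and in low degree for principal torus bundles (\cite{CC:euler}, \cite{J:tor}).
See Jammes \cite{J:sur} for the question of a general lower bound in terms of the volume.
\end{itemize}

We answer all three parts of Problem \ref{prob:main} affirmatively.

\begin{thm}\label{thm:top}
There is $C=C(n,D)$ such that the following hold for all $0<v\le1/2$.
\begin{enumerate}
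\item For any $M\in\mathcal A(n,D,v)$, the torsion subgroup of $H_*(M;\Z)$ has order at most $v^{-C}$.
\item The simply connected spaces in $\mathcal A(n,D,v)$ fall into at most $v^{-C}$ homotopy types.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:spec}
There is $C=C(n,D)$ such that the following hold for all $0<v\le1/2$ and all closed Riemannian manifolds $M\in\mathcal A(n,D,v)$.
\begin{enumerate}
\item If a real current $T$ is the boundary of a normal current, then $T=\partial S$ for a normal current $S$ with mass $\mathbf M(S)\le v^{-C}\,\mathbf M(T)$.
\item If the curvature operator of $M$ is $\ge-1$, then every positive eigenvalue of the Hodge Laplacian, on forms of any degree, is at least $v^{C}$.
\end{enumerate}
\end{thm}

\begin{rem}
If $|\sec|\le1$, then the curvature operator is bounded in terms of $n$, so Theorem \ref{thm:spec}(2) applies after a fixed rescaling.
In this case the volume is at least $c(n)\min\{\mathrm{inj},1\}^n$, so the eigenvalue bound is also polynomial in the injectivity radius.
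\end{rem}

\begin{rem}
The form of these bounds is optimal.
All three quantities do grow like powers of $1/v$, and the exponents cannot be chosen independently of $D$, even for simply connected $7$-manifolds with $|\sec|\le1$.
In particular, the first positive eigenvalue admits no lower bound of the form $c(n,D)\vol(M)^{a(n)}$.
See Appendix \ref{sec:A}.
\end{rem}

\begin{rem}
Our exponents come from a compactness argument and are not explicit.
For nonnegatively curved spaces of diameter $1$ they depend only on $n$.
We do not count diffeomorphism types, or homotopy types with nontrivial fundamental group.
\end{rem}

The proof starts from an idea of Fujioka (\cite{F:good}, \cite{F:euler}).
He lifts a good covering of the limit space, in the sense of Mitsuishi-Yamaguchi \cite{MY}, to the collapsing space.
Each nonempty intersection of the lifted sets is homotopy equivalent to a small ball, called a regular fiber, and the Mayer-Vietoris double complex then computes the Euler characteristic.
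We keep this complex over $\Z$, together with the sizes of its chains.
The deformations onto the fibers are gradient flows, so they are uniformly Lipschitz.
We rescale each fiber and repeat the argument, as in Yamaguchi \cite{Y:ess}.
The repetition stops after boundedly many steps because, as in Gromov \cite{G:bet}, each step produces a new direction.
Moreover, no step has to go below a scale that is a power of $v$.
As a result, the chain complex is equivalent, by maps of polynomial size, to a complex of bounded rank with polynomial entries (Proposition \ref{prop:main}).
Both theorems are deduced from this.

\step{Organization}
Section \ref{sec:pre} constructs good coverings with explicit constants and sets up chain complexes with polynomial bounds.
Section \ref{sec:prf} proves Theorems \ref{thm:top} and \ref{thm:spec}.
Appendix \ref{sec:A} contains the examples.

\section{Preliminaries}\label{sec:pre}

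We use the basic theory of Alexandrov spaces as in \cite{BGP} and \cite{AKP}.
All spaces have curvature $\ge-1$, and $\tilde\angle$ is the comparison angle in the hyperbolic plane.
The volume of a $k$-dimensional space is its $k$-dimensional Hausdorff measure.
We write $d_q$ for the distance function from $q$.

A locally Lipschitz function $h$ on an open set is \textit{$\lambda$-concave} if $h\circ\gamma(t)-\lambda t^2/2$ is concave for every unit speed shortest path $\gamma$ in this set.
For example, $d_q$ is $(\coth a)$-concave on $\{d_q>a\}$.
The minimum of finitely many $\lambda$-concave functions is $\lambda$-concave.
The gradient flow of such a function has the following properties (\cite[Sections 1--2]{Pet}, \cite{AKP}).
\begin{itemize}
\item Gradient curves exist as long as they stay in a compact subset of the domain.
Their speed is $|\nabla h|\le\Lip h$, and $h$ increases along them at the rate $|\nabla h|^2$.
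\item In time $t$, the distance between two gradient curves is multiplied by at most $e^{\lambda t}$, provided they remain joined by shortest paths in the domain.
\item If a shortest path from $x$ to $z$ lies in the domain, then
\begin{equation}\label{eq:grad}
|\nabla_xh|\ge\frac{h(z)-h(x)}{|xz|}-\frac\lambda2|xz|.
\end{equation}
\end{itemize}
The first two properties immediately give the next lemma.

\begin{lem}\label{lem:flow}
Let $h$ be $\lambda$-concave and $L$-Lipschitz.
Suppose $\{h\ge a\}$ is compact and $|\nabla h|\ge c>0$ on $\{a\le h\le b\}$.
Then the gradient flow for time $(b-a)/c^2$ deforms $\{h\ge a\}$ into $\{h\ge b\}$, and $h$ does not decrease during the deformation.
This homotopy is locally Lipschitz, with a constant depending only on $\lambda$, $L$, and $(b-a)/c^2$.
\end{lem}

The following is Perelman's construction of strictly concave functions (\cite{Per:mor}, cf.\ \cite{K}), with the dependence on the volume made explicit.

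\begin{lem}\label{lem:bump}
There is $C_0=C_0(n)$ with the following property.
Let $X$ be an Alexandrov space of dimension $1\le k\le n$, let $p\in X$, and let
\[0<\eps\le\min\{1/C_0,\ \vol B(p,1)\}.\]
Then there are $r\in[\eps^{C_0},\eps]$ and a $2$-Lipschitz $(-1)$-concave function $h$ on $B(p,r)$ such that $h>0$ on $B(p,r/100)$ and $h\le-r/100$ outside $B(p,r/10)$.
\end{lem}

\begin{proof}
In this proof $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line.
We assume that $\eps$ is small in terms of $n$, and put $\theta=\eps^4$ and $\eta=\eps^{4n+9}$.

\step{A strictly concave function}
A ball of radius $t\le1$ has volume at most $Ct^k$.
Hence $B(p,1)\setminus B(p,\eps^2)$ has volume at least $\eps/2$, and contains a $\theta$-separated set with at least $c\eps\theta^{-k}$ points.
Among these we can find $q_1,\dots,q_N$ whose distances to $p$ differ by at most $\theta/2$, where
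\[c\eps\theta^{1-k}\le N\le C\theta^{-k}.\]
The upper bound comes from the Bishop-Gromov inequality.
If $x\in B(p,\theta/10)$, then the distances $|xq_\beta|$ are at most $2$ and differ by at most $0.7\theta$.
Thus $\tilde\angle q_\beta xq_{\beta'}\ge c\theta$ for $\beta\ne\beta'$.

Put $u_\beta=d_{q_\beta}-|q_\beta p|$, and let $\gamma$ be a shortest path in $B(p,\theta/10)$.
For almost all $t$, each $(u_\beta\circ\gamma)'(t)$ exists and equals minus the cosine of the angle between $\gamma$ and any shortest path to $q_\beta$.
The space of directions at $\gamma(t)$ is a spherical suspension whose poles are the directions of $\gamma$.
Its equator has curvature $\ge1$ and dimension $k-2$ (it is empty if $k=1$ and has at most two points if $k=2$).
So a $c\theta$-separated set in the $c\theta/4$-neighborhood of the equator has at most $C\theta^{2-k}$ points, which is fewer than $N$.
It follows that
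\[\sum_\beta\big((u_\beta\circ\gamma)'\big)^2\ge c\theta^2\quad\text{almost everywhere}.\]

For $r\le\eta^2$, define a function on $B(p,r)$ by
\[w=\frac1N\sum_\beta\Big(u_\beta-\frac{u_\beta^2}{2r}\Big).\]
The derivative of $s-s^2/2r$ lies in $[0,2]$ for $|s|\le r$, and $u_\beta$ is $C\eps^{-2}$-concave.
Hence $w$ is $2$-Lipschitz, $w(p)=0$, and in the sense of distributions
\[(w\circ\gamma)''\le C\eps^{-2}-\frac{c\theta^2}{Nr}\le-\frac\eta r.\]

\step{Choice of the radius}
Put $r_i=\eta^{2i+2}$ and start with $Q=\{q_1\}$.
For $i=1,2,\dots$, look for a point $x$ with $r_i/10\le|px|<r_i$ and $\tilde\angle qpx\ge\pi/6$ for all $q\in Q$.
If there is one, add it to $Q$; otherwise stop and set $r=r_i$.
The directions from $p$ to the points of $Q$ are $\pi/6$-separated, so we stop at some $i\le C$.

All points of $Q$ are at distance at least $r/(10\eta^2)$ from $p$.
Hence $g=\min_{q\in Q}(d_q-|qp|)$ is $(C\eta^2/r)$-concave on $B(p,r)$.
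We have $g\ge-d_p$ everywhere.
By the stopping condition and the law of cosines, $g\le-\frac34d_p$ where $r/10\le d_p<r$.
The function
\begin{equation}\label{eq:h}
h=g+\frac w{10}+\frac r{50}
\end{equation}
is $(-\eta/20r)$-concave and has all the required properties.
\end{proof}

\begin{rem}\label{rem:lift}
Suppose that spaces $M_j$ converge to $X$, possibly with collapse, and that $p_j\to p$.
Replace the points $q_\beta$ and $q\in Q$ in \eqref{eq:h} by points of $M_j$ converging to them, and keep all the constants.
This defines the \textit{lifts} $h_j$ of $h$ on $B(p_j,r/2)$, which converge to $h$.
For large $j$ they are $2$-Lipschitz and $\lambda$-concave, with $\lambda>0$ independent of $j$.
They need not be concave.
\end{rem}

Given finitely many functions $h_\alpha$ as in Lemma \ref{lem:bump}, put $U_\alpha=\{h_\alpha>0\}$.
For a nonempty set $A$ of indices, put $h_A=\min_{\alpha\in A}h_\alpha$ and $U_A=\bigcap_{\alpha\in A}U_\alpha$.
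The next lemma says that these sets form a good covering of their union (cf.\ \cite{MY}).

\begin{lem}\label{lem:good}
If $U_A\ne\emptyset$, then $\{h_A\ge0\}$ is convex and $h_A$ has a unique maximum point $p_A$.
There is a contraction $U_A\times[0,1]\to U_A$ to $p_A$, which is $1$-Lipschitz in the first variable and $2$-Lipschitz in the second, and along which $h_A$ does not decrease.
\end{lem}

\begin{proof}
A shortest path between two points of $\{h_\alpha\ge0\}$ stays in the domain of $h_\alpha$.
This gives the convexity and the uniqueness of $p_A$.
The gradient flow $\Phi_t$ of $h_A$ fixes $p_A$ and is $e^{-t}$-Lipschitz on $U_A$.
In particular $|\Phi_t(x)\Phi_{t+s}(x)|\le2se^{-t}$.
Reparametrize it by $1-e^{-t}\in[0,1]$.
\end{proof}

We now turn to chain complexes.
Fix a nonprincipal ultrafilter on the positive integers and a sequence $P_j\ge2$.
From now on, limits are taken along this ultrafilter, and assertions about $j$ are understood to hold for almost all $j$ with respect to it.
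A sequence of numbers is \textit{polynomial} if its absolute value is at most $P_j^C$ for some constant $C$.

\begin{dfn}\label{dfn:poly}
A \textit{sized group} is a free abelian group with a basis, each element $e$ of which has a \textit{size} $|e|\ge1$.
We put $|\sum a_ie_i|=\sum|a_i||e_i|$.
A sequence of homomorphisms $T_j$ between sized groups is \textit{polynomial} if there is $C$ such that $|T_je|\le(P_j|e|)^C$ for all basis elements $e$.
\end{dfn}

Taking $C\ge1$, the same inequality then holds for all elements.
So sequences of sized groups and polynomial homomorphisms form an additive category, in which we identify morphisms that agree for almost all $j$.
Complexes, chain maps, and homotopies will be taken in this category.
The exponent $C$ may depend on the degree; in the end only finitely many degrees are used.

A complex $E$ has \textit{bounded rank} if its total rank is finite and independent of $j$, and all its basis elements have size $1$.
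Thus $E$ is given by finitely many integer matrices of fixed dimensions with polynomial entries.
A complex is \textit{perfect} if it is homotopy equivalent to one of bounded rank.

\begin{lem}\label{lem:perf}
\begin{enumerate}
\item If two terms of a degreewise split short exact sequence of complexes are perfect, then so is the third.
\item If the identity of a complex factors up to homotopy through a perfect complex, then the complex is perfect.
\item A perfect complex that vanishes in negative degrees is homotopy equivalent to a complex of bounded rank that vanishes in negative degrees.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the ring of polynomial sequences of integers, modulo the ultrafilter.
It is a B\'ezout domain, since the greatest common divisor of two integers is a linear combination of them with coefficients no larger than they are.
Hence finitely generated projective $R$-modules are free.
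Complexes of bounded rank are the same as bounded complexes of finitely generated free $R$-modules.

These are closed under shifts and mapping cones, which gives (1).
Idempotents split in the bounded homotopy category of finitely generated projective modules over any ring (\cite[Theorem 2.8]{BS}), which gives (2).
For (3), suppose that the lowest nonzero term of the complex of bounded rank has negative degree.
Then the differential into this term is a split surjection, and its kernel is free.
Cancel this term and repeat.
\end{proof}

For subsets $Z_j$ of metric spaces, let $C_*(Z_j)$ be the complex generated by the Lipschitz singular simplices $\sigma$, with $|\sigma|=1+\Lip\sigma$.
Maps and homotopies whose local Lipschitz constants are polynomial induce chain maps and chain homotopies, by the usual formulas.
In particular, multiplying the metric by a polynomial factor $\ge1$ does not change the complex up to isomorphism.
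For a family $\mathcal U$ of subsets, let $C^{\mathcal U}_*$ be the subcomplex generated by the simplices that lie in a member of $\mathcal U$.

\begin{lem}\label{lem:small}
Let $\mathcal U_j$ be a covering of $Z_j$ with Lebesgue number $\ell_j$, where $1/\ell_j$ is polynomial.
Then the inclusion $C_*^{\mathcal U_j}\to C_*(Z_j)$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Use the subdivision operators of \cite[Proposition 2.21]{H}.
In a fixed degree, a simplex $\sigma$ becomes small after $m\le C\log(2+|\sigma|/\ell_j)$ barycentric subdivisions.
The operators applied to $\sigma$ produce at most $C^{m+1}$ simplices.
Each of these is the composition of $\sigma$ with an affine map between standard simplices, so it has size at most $C|\sigma|$.
\end{proof}

\section{Proof}\label{sec:prf}

Both theorems will follow from the next statement.

\begin{prop}\label{prop:main}
If $M_j\in\mathcal A(n,D,1/P_j)$, then $C_*(M_j)$ is perfect.
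\end{prop}

\begin{proof}
Call a sequence of $n$-dimensional Alexandrov spaces \textit{admissible} if there is $C$ such that all unit balls in the $j$-th space have volume at least $P_j^{-C}$.
By the Bishop-Gromov inequality, the given sequence is admissible, and admissibility is preserved when the metrics are multiplied by factors $\ge1$.
Call a sequence of inclusions \textit{tame} if the induced chain map factors up to homotopy through a perfect complex.

For a point $p$ of an Alexandrov space of dimension $\le n$, let $\nu(p)$ be the largest number of shortest paths from $p$ with pairwise angles greater than $\pi/12$.
It is bounded in terms of $n$.
For $N\ge1$ we consider the following two assertions about all admissible sequences with pointed limit $(M_j,p_j)\to(X,p)$.
\begin{itemize}
\item[$(\mathrm L_N)$]
If $\nu(p)\ge N$, then for any $R>0$ there is $0<r<R$ such that $B(p_j,r)\subset B(p_j,R)$ is tame.
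\item[$(\mathrm B_N)$]
If $0<a<b$ and $\nu\ge N$ on $B(p,b)$, then $B(p_j,a)\subset B(p_j,b)$ is tame.
\end{itemize}
Both are vacuous for large $N$.
We prove them by reverse induction on $N$.

\step{Step 1. $(\mathrm L_N)$ implies $(\mathrm B_N)$}
Since $N\ge1$, we have $\dim X\ge1$.
Applying Lemma \ref{lem:bump} in $X$, cover $\bar B(p,a)$ by finitely many sets $U_\alpha=\{h_\alpha>0\}$, where the domains of the $h_\alpha$ have closures in $B(p,b)$.
After subtracting a small generic constant from all $h_\alpha$, we may assume that no $h_A$ has maximum value $0$.
Let $h_{\alpha,j}$ be the lifts of Remark \ref{rem:lift}, and define $h_{A,j}$, $U_{\alpha,j}$, and $U_{A,j}$ accordingly.
If $U_A$ is empty, then so is $U_{A,j}$.

Suppose $U_A\ne\emptyset$.
We claim that $C_*(U_{A,j})$ is perfect.
Take $p_{A,j}\to p_A$ and $R>0$ with $B(p_{A,j},R)\subset U_{A,j}$, and let $r$ be given by $(\mathrm L_N)$ at $p_A$.
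Choose $0<t<h_A(p_A)$ such that $\{h_A\ge t\}\subset B(p_A,r/2)$.

Let $x\in X$ satisfy $0\le h_A(x)\le t$.
By concavity, a point $z$ sufficiently close to $x$ on a shortest path to $p_A$ satisfies
\[h_A(z)-h_A(x)>\lambda|xz|^2,\]
where $\lambda$ is the semiconcavity constant of the lifts.
By \eqref{eq:grad}, $|\nabla h_{A,j}|\ge\lambda|xz|/4$ at all points of $M_j$ sufficiently close to $x$.
By compactness, $|\nabla h_{A,j}|$ has a positive lower bound independent of $j$ on $\{0\le h_{A,j}\le t\}$.
Lemma \ref{lem:flow} now gives a uniformly locally Lipschitz deformation of $U_{A,j}$, within itself, into $B(p_{A,j},r)$.
Hence the identity of $C_*(U_{A,j})$ factors up to homotopy through the tame inclusion $B(p_{A,j},r)\subset B(p_{A,j},R)$.
The claim follows from Lemma \ref{lem:perf}(2).

For any sets $V_1,\dots,V_l$ there is a Mayer-Vietoris sequence
\[0\to C_*^{\{V_\alpha\cap V_l\}_{\alpha<l}}\to C_*^{\{V_\alpha\}_{\alpha<l}}\oplus C_*(V_l)\to C_*^{\{V_\alpha\}_{\alpha\le l}}\to0,\]
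which is split in each degree by maps sending simplices to simplices.
By induction on the number of sets, the claim and Lemma \ref{lem:perf}(1) show that $C_*^{\mathcal U_j}$ is perfect, where $\mathcal U_j=\{U_{\alpha,j}\}_\alpha$.
These sets lie in $B(p_j,b)$ and cover $B(p_j,a)$ with a Lebesgue number independent of $j$.
By Lemma \ref{lem:small}, the map $C_*(B(p_j,a))\to C_*(B(p_j,b))$ factors up to homotopy through $C_*^{\mathcal U_j}$.

\step{Step 2. $(\mathrm L_{N+1})$ and $(\mathrm B_{N+1})$ imply $(\mathrm L_N)$}
We may assume $\nu(p)=N$.
Choose points $q_1,\dots,q_N$ with $\tilde\angle q_\beta pq_{\beta'}>\pi/12$ for $\beta\ne\beta'$, and take $q_{\beta,j}\to q_\beta$.
By the maximality of $N$, every $x\ne p$ satisfies $\tilde\angle q_\beta px\le\pi/12$ for some $\beta$.
Fix $\lambda>0$ and $0<r_0<R$ such that all $d_{q_{\beta,j}}$ are $\lambda$-concave on $B(p_j,4r_0)$ and $\lambda r_0\le1/10$.
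We take $r_0$ so small that the same bound holds for the distance function on the corresponding comparison triangles.

For $y\in B(p_j,r_0)$, define
\[\delta_j(y)=\sup\big\{|xy|\ :\ x\in B(p_j,r_0)\setminus\{y\},\ \tilde\angle q_{\beta,j}yx\ge\pi/6\text{ for all }\beta\big\},\]
where $\sup\emptyset=0$.
The preceding paragraph shows that $\delta_j(p_j)\to0$.

Choose $\eps_j\le r_0/100$, with $1/\eps_j$ polynomial, such that Lemma \ref{lem:bump} applies at every point of $M_j$.
Put $\rho_j=\eps_j^{C_0}/400$.
By Lemma \ref{lem:good}, every closed ball of radius $2\rho_j$ in $M_j$ has a uniformly Lipschitz contraction within the concentric ball of radius $\eps_j$.

We next move the center.
Start with $y=p_j$.
As long as $\delta_j(y)>\rho_j$ and there is $y'\in B(y,10\delta_j(y))$ with $\delta_j(y')<\delta_j(y)/2$, replace $y$ by $y'$.
The process ends at a point $\hat p_j$ with $|p_j\hat p_j|\le20\delta_j(p_j)\to0$.
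The number $\delta_j=\delta_j(\hat p_j)$ tends to $0$, and one of the following holds:
\begin{itemize}
\item[(i)] $\delta_j\le\rho_j$;
\item[(ii)] $\delta_j>\rho_j$, and $\delta_j(y)\ge\delta_j/2$ for all $y\in B(\hat p_j,10\delta_j)$.
\end{itemize}

Consider the $1$-Lipschitz $\lambda$-concave function
\[g_j=\min_\beta\big(d_{q_{\beta,j}}-|q_{\beta,j}\hat p_j|\big)\]
on $B(p_j,r_0)$.
It vanishes at $\hat p_j$.
If $|\hat p_jx|>\delta_j$, then $\tilde\angle q_{\beta,j}\hat p_jx<\pi/6$ for some $\beta$, and therefore
\begin{equation}\label{eq:sharp}
g_j(x)\le-\Big(\cos\frac\pi6-\lambda r_0\Big)|\hat p_jx|\le-\frac34|\hat p_jx|.
\end{equation}
Thus $\{g_j\ge-r_0/4\}$ is a compact subset of $\bar B(\hat p_j,r_0/3)$, and it contains $B(p_j,r_0/5)$.
Put $s_j=\max\{\delta_j,\rho_j\}$.
By \eqref{eq:sharp} and \eqref{eq:grad} with $z=\hat p_j$, we have $|\nabla g_j|\ge1/2$ on $\{-r_0/4\le g_j\le-3s_j/2\}$.
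By Lemma \ref{lem:flow} and \eqref{eq:sharp}, there is a uniformly locally Lipschitz deformation of $B(p_j,r_0/5)$, within $B(p_j,r_0)$, into $\bar B(\hat p_j,2s_j)$.
It remains to show that the inclusion of this last ball in $B(p_j,R)$ is tame.

In case (i), the ball has a uniformly Lipschitz contraction in $B(p_j,R)$, and we are done.

In case (ii), $1/\delta_j$ is polynomial.
Let $(Y,o)$ be the limit of the admissible sequence $(\delta_j^{-1}M_j,\hat p_j)$.
It has nonnegative curvature.
Let $y\in B(o,4)$, and take $y_j\to y$.
By (ii) there is $x_j$ with $|x_jy_j|\ge\delta_j/3$ and $\tilde\angle q_{\beta,j}y_jx_j\ge\pi/6$ for all $\beta$.
Take the initial segments of length $\delta_j/3$ of shortest paths from $y_j$ to $x_j,q_{1,j},\dots,q_{N,j}$.
They converge to $N+1$ shortest paths from $y$.
By the monotonicity of comparison angles, the angle between any two of these is at least $\pi/6$ or at least one of the angles $\tilde\angle q_\beta pq_{\beta'}$.
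Hence $\nu(y)\ge N+1$.
By $(\mathrm B_{N+1})$, the inclusion $B(\hat p_j,3\delta_j)\subset B(\hat p_j,4\delta_j)$ is tame for the rescaled metrics.
Since the scaling factor is polynomial, it is also tame for the original metrics.
This proves $(\mathrm L_N)$.

\step{Step 3. Conclusion}
Return to the sequence in the statement.
The volume bound shows that the reciprocal of the diameter of $M_j$ is polynomial.
After rescaling, we may therefore assume that the diameters lie in $[1,D+1]$.
Then the limit is not a point, so $\nu\ge1$ on it.
By $(\mathrm B_1)$ with $a>D+1$, the identity of $M_j$ is tame.
Apply Lemma \ref{lem:perf}(2).
\end{proof}

We now transfer this to a finite simplicial complex and to currents.
On normal currents we use the norm $\mathbf N(T)=\mathbf M(T)+\mathbf M(\partial T)$ (see \cite[Section 4.1]{Fe}).

\begin{lem}\label{lem:nerve}
Let $M_j\in\mathcal A(n,D,1/P_j)$.
There are finite simplicial complexes $K_j\simeq M_j$, with polynomially many vertices, such that the following hold.
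\begin{enumerate}
\item The simplicial chain complex $C_*(K_j)$, with all simplices of size $1$, is perfect.
\item If the $M_j$ are Riemannian manifolds, then the complex of normal currents in $M_j$ is homotopy equivalent to $C_*(K_j;\R)$ with the $\ell^1$-norm, by linear maps and homotopies with polynomial operator norms.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the index $j$.
By Lemma \ref{lem:bump}, there is $\rho$, with $1/\rho$ polynomial, such that every ball $B(p,\rho)$ lies in a set $\{h>0\}$ given by that lemma.
Take such a set $U_\alpha$ for each point $p_\alpha$ of a maximal $\rho/2$-separated set.
The covering $\mathcal U=\{U_\alpha\}$ has polynomially many members and Lebesgue number at least $\rho/2$.
Its nerve $K$ is homotopy equivalent to $M$ by Lemma \ref{lem:good} and the nerve theorem.

Consider the Mayer-Vietoris double complex $\bigoplus_{|A|=q+1}C_k(U_A)$.
Augment its rows by $C^{\mathcal U}_k$.
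They are then contracted by the operator which adds to $A$ the first index $\alpha$ such that $U_\alpha$ contains the given simplex.
Alternatively, augment its columns by $C_q(K)$.
They are then contracted by means of Lemma \ref{lem:good}.

In either case, let $s$ be the contraction and let $d$ be the total differential of the augmented double complex.
Then $ds+sd=1+u$, where $u$ is nilpotent in each total degree, of order bounded in terms of that degree.
Hence $s(1+u)^{-1}$ is a polynomial contraction of the cone of the augmentation.
Thus $C_*(K)$ and $C^{\mathcal U}_*$ are both homotopy equivalent to the total complex.
Lemma \ref{lem:small} and Proposition \ref{prop:main} give (1).

For (2), replace $C_k(U_A)$ by the space of normal $k$-currents with compact support in $U_A$.
Choose a partition of unity $\{\phi_\alpha\}$ with polynomial Lipschitz constants, where $\phi_\alpha$ is supported in $\bar B(p_\alpha,3\rho/4)$.
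The rows, augmented by the normal currents in $M$, are contracted by multiplication with the $\phi_\alpha$.
The columns, augmented by $C_q(K;\R)$, are contracted by the homotopy formula for the contractions of Lemma \ref{lem:good}, which preserve compactness of supports.
These operators have polynomial norms, and the same argument applies.
\end{proof}

To bound a quantity by $v^{-C}$ on $\mathcal A(n,D,v)$, it suffices to show that it is polynomial along every sequence $M_j\in\mathcal A(n,D,1/P_j)$.
Indeed, if no $C$ works, then there is a sequence along which the quantity exceeds $P_j^j$.
We use this reduction in the proofs below and omit the index $j$.

\begin{proof}[Proof of Theorem \ref{thm:top}(1)]
By Lemma \ref{lem:nerve}, for $k\le n$ we have $H_k(M;\Z)\cong H_k(E)$, where $E$ has bounded rank.
The order of the torsion of $H_k(E)$ divides every nonzero minor of maximal order of the differential $E_{k+1}\to E_k$.
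These minors are polynomial.
The homology of $M$ vanishes above degree $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
By Lemma \ref{lem:nerve}, there are a complex $E$ of bounded rank, a chain map $f$ from the normal currents to $E\otimes\R$, a chain map $g$ in the opposite direction, and a homotopy $s$ with $1-gf=\partial s+s\partial$.
All of them have polynomial operator norms.
Let $T$ be a boundary, so that $\mathbf N(T)=\mathbf M(T)$.
Then $fT$ is a boundary in $E\otimes\R$.
A nonzero minor of an integer matrix has absolute value at least $1$.
So Cramer's rule gives $y$ with $\partial y=fT$, whose norm is at most a polynomial multiple of that of $fT$.
The current $S=gy+sT$ proves (1).

For (2), let $0<\mu\le1$ be an eigenvalue.
By the Hodge decomposition, there is a nonzero form $\omega$ of some degree with $d^*d\omega=\mu\omega$.
The current $T(\phi)=\int_M\langle\phi,\omega\rangle$ is the boundary of the normal current $\psi\mapsto\mu^{-1}\int_M\langle\psi,d\omega\rangle$.
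Take $S$ as in (1).
Then
\[\|\omega\|_2^2=T(\omega)=S(d\omega)\le C'v^{-C}\|\omega\|_1\|d\omega\|_\infty,\]
where $C'$ denotes constants depending only on $n$ and $D$.
The form $d\omega$ is an eigenform with eigenvalue $\mu\le1$, and the curvature term in the Bochner formula is bounded below in terms of $n$.
Moser iteration (see \cite[Chapter 9]{P}) therefore gives
\[\|d\omega\|_\infty\le C'\vol(M)^{-1/2}\|d\omega\|_2=C'\vol(M)^{-1/2}\sqrt\mu\,\|\omega\|_2.\]
Since $\|\omega\|_1\le\vol(M)^{1/2}\|\omega\|_2$, we obtain $1\le C'v^{-C}\sqrt\mu$.
As $v\le1/2$, the factor $C'$ can be absorbed into the exponent.
\end{proof}

To count homotopy types, we pass to nilpotent simplicial groups, where the count comes from the polynomial growth of nilpotent groups.
This is in the spirit of Gromov's polynomial bound for the number of homotopy classes of Lipschitz maps \cite{G:dil}.
We refer to \cite{Cu:sur} for simplicial groups.

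For a simplicial group $G$, let $N_qG=\bigcap_{i\ge1}\ker d_i$ be its Moore complex, with differential $\partial=d_0$.
Let $\gamma_iG$ be its lower central series and $\overline WG$ its classifying space.
We use Curtis' connectivity theorem \cite{Cu} in the following form: if $G$ is a connected free simplicial group, then $\pi_q(\gamma_iG)=0$ for $i>2^{q+1}$.

\begin{proof}[Proof of Theorem \ref{thm:top}(2)]
Put $r=2^{n+1}$.
By a \textit{model} we mean a simplicial group built from the trivial group by attaching finitely many cells of dimension $\le n+1$, in the category of simplicial groups that are nilpotent of class $\le r$.
Attaching a $q$-cell along $z\in N_{q-1}$ with $\partial z=1$ means freely adjoining a generator $x$ in degree $q$, together with its degeneracies, such that $d_0x=z$ and $d_ix=1$ for $i\ge1$.
In each degree, a model is a free nilpotent group with a distinguished basis, so its elements have a word length.

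We claim that, for some $C=C(n,D)$, every simply connected $M\in\mathcal A(n,D,v)$ has the same $(n+1)$-st Postnikov section as $\overline WG'$, where $G'$ is a model with at most $C$ cells, attached along elements of length at most $v^{-C}$.
This implies the theorem.
Indeed, balls in a free nilpotent group of fixed rank and class grow polynomially, so the number of such models is at most a power of $1/v$.
Moreover, a simply connected space whose homology vanishes above degree $n$ is determined up to homotopy by its $(n+1)$-st Postnikov section.
As before, it suffices to find, along any sequence, models with a bounded number of cells and attaching elements of polynomial length.

\step{Linear estimates}
Let $K$ be given by Lemma \ref{lem:nerve}, and let $T\subset K$ be a maximal tree.
Paths in $T$ have polynomial length, so $C_*(T)$ is homotopy equivalent to $\Z$.
Hence $C_*(K,T)$ is perfect.
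Let $G$ be Kan's loop group of the reduced simplicial set $K/T$.
It is a connected free simplicial group with $\overline WG\simeq M$, and the faces of its generators are words of length at most $2$.
The normalized complex $NA$ of its abelianization $A$ is $C_{*+1}(K,T)$, up to sign.

By Lemma \ref{lem:perf}(3), there is a homotopy equivalence $g:E\to NA$, where $E$ has bounded rank and vanishes in negative degrees.
Let $A'$ be the simplicial abelian group with $NA'=E$.
In each degree, the Dold-Kan correspondence is given by universal formulas.
So $g$ defines a simplicial homotopy equivalence $A'\to A$, for which all maps and homotopies are polynomial.

Let $L_i(A)=\gamma_iG/\gamma_{i+1}G$ be the $i$-th free Lie power of $A$, with the basic commutators as a basis of size $1$.
The functor $L_i$, applied degreewise, preserves simplicial homotopies and takes polynomial maps to polynomial maps.
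Consequently:
\begin{equation}\label{eq:cone}
\text{the cone of $NL_i(A')\to NL_i(A)$ has a polynomial contraction.}
\end{equation}

We need two more elementary facts, for $i\le r$ and in a fixed degree $q$.
First, a word of length $\ell$ that lies in $\gamma_i$ has a class in $L_i$ of size at most $C\ell^i$, with $C$ independent of the rank.
This follows from the Magnus expansion, since each monomial of degree $i$ involves at most $i$ letters.
Second, an element of $N_qL_i$ of polynomial size is the class of an element of $N_q\cap\gamma_i$ of polynomial length.
To see this, represent it by a product of basic commutators and apply the operations $w\mapsto w\,(s_{l-1}d_lw)^{-1}$ for $l=q,\dots,1$.
The second fact holds in any degreewise free nilpotent simplicial group in which the faces of the generators have polynomial length.

\step{Construction of the model}
Put $\bar G=G/\gamma_{r+1}G$.
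We construct a model $G'$, with one $q$-cell for each basis element of $E_q$ for $q\le n+1$, and a homomorphism $\phi:G'\to\bar G$ whose abelianization is the restriction of $g$ to the $(n+1)$-skeleton of $A'$.
The attaching elements and the images of the cells will have polynomial length.
For $0$-cells we simply choose such images.

Suppose this has been done below degree $q$, and let $x\in E_q$ be a basis element.
Choose $z\in N_{q-1}G'$ and $y\in N_q\bar G$ of polynomial length which abelianize to $\partial x$ and $g(x)$.
Consider the errors
\[a=\partial z\in N_{q-2}G',\qquad b=\phi(z)^{-1}\partial y\in N_{q-1}\bar G,\]
where $a=1$ if $q=1$.
They lie in $\gamma_2$ and satisfy $\partial a=1$ and $\partial b=\phi(a)^{-1}$.

If both errors lie in $\gamma_i$, then their classes $[a]$ and $[b]$ in $L_i$ have polynomial size and form a cycle of the cone in \eqref{eq:cone}.
So there are $z_1\in N_{q-1}L_i(A')$ and $y_1\in N_qL_i(A)$ of polynomial size with
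\[\partial z_1=[a],\qquad\partial y_1-g(z_1)=[b].\]
In degree $q-1$ the abelianization of $G'$ is already all of $A'$.
Hence we can lift $z_1$ and $y_1$ to elements of polynomial length in $N_{q-1}G'\cap\gamma_i$ and $N_q\bar G\cap\gamma_i$, denoted by the same letters.
After replacing $z$ by $zz_1^{-1}$ and $y$ by $yy_1^{-1}$, the errors lie in $\gamma_{i+1}$, and the abelianizations are unchanged.
After $r-1$ such corrections the errors are trivial, and the lengths are still polynomial.
Attach a $q$-cell along $z$ and send it to $y$.
This completes the construction, which has a bounded number of steps.

By \eqref{eq:cone}, $\phi$ induces an $(n+1)$-connected map on each quotient $\gamma_i/\gamma_{i+1}$.
So $\phi$ itself is $(n+1)$-connected.
By Curtis' theorem, $G\to\bar G$ is an isomorphism on $\pi_q$ for $q\le n$.
Thus both maps in
\[M\simeq\overline WG\longrightarrow\overline W\bar G\longleftarrow\overline WG'\]
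are isomorphisms on $\pi_q$ for $q\le n+1$.
This proves the claim.
\end{proof}

\appendix

\section{}\label{sec:A}

Here we show that the exponents in Theorems \ref{thm:top} and \ref{thm:spec} must depend on the diameter.
The examples are circle bundles; compare \cite{CC:euler} for the relation between their small eigenvalues and the Euler class.

\begin{prop}
For every $N\ge1$ there is $D$ such that the following hold for arbitrarily small $v$.
Consider the simply connected closed Riemannian manifolds in $\mathcal A(7,D,v)$ with $|\sec|\le1$ and curvature operator $\ge-1$.
\begin{enumerate}
\item One of them has homology torsion of order at least $v^{-N}$.
\item They represent at least $v^{-N}$ homotopy types.
\item One of them has a positive eigenvalue at most $v^N$ on $3$-forms.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(X,g)$ be a simply connected closed Riemannian $6$-manifold with torsion-free homology and $H^3(X)=0$.
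In this proof $c$ and $C$ depend only on $X$.
Let $m$ be a large integer, and let $e\in H^2(X;\Z)$ be a primitive class of norm at most $Cm$.
The circle bundle $\pi:M\to X$ with Euler class $e$ is simply connected.
Choose a connection form $\theta$ with integral $1$ over the fibers and $d\theta=\pi^*F$, where $F$ is harmonic.
Give $M$ the metric $\pi^*g+m^{-2}\theta^2$.

Since $F/m$ is bounded in $C^1$, the curvature and the diameter of $M$ are bounded independently of $e$ and $m$.
Its volume is $\vol(X)/m$.
After a fixed rescaling, $M$ belongs to the class under consideration, with $v=c/m$.

For (1) and (2), let $X$ be the connected sum of $N+1$ copies of $\mathbb{CP}^3$.
Let the coordinates $e_0,\dots,e_N$ of $e$ be distinct primes in $[m/2,m]$.
The Gysin sequence gives $H^4(M;\Z)=\bigoplus_i\Z/e_i$.
This group has order at least $(m/2)^{N+1}$, and at least $c(m/\log m)^{N+1}$ different groups occur.

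For (3), we use Wall's theorem \cite{Wa}, which implies that every symmetric trilinear form with values in $6\Z$ on a finitely generated free abelian group is the cup product form on $H^2$ of some $X$ as above.
Take a basis $a,b,x_1,\dots,x_N,y_1,\dots,y_N$ whose only nonzero triple products are
\[a^3=b^3=6,\qquad ax_iy_i=6\quad(i\le N),\qquad bx_{i+1}y_i=6\quad(i<N).\]
Let $e=a-mb$.
Multiplication by $e$ is injective on $H^2(X;\R)$.
The class $\xi=\sum_im^{1-i}x_i$ has norm at least $c$.
The product $e\xi$ pairs to zero with every basis element except $y_N$, and $e\xi y_N=6m^{1-N}$.

Represent $\xi$ by a harmonic form, and write $F\wedge\xi=\zeta+d\beta$ with $\zeta$ harmonic.
Then $\|\zeta\|_2\le Cm^{1-N}$.
The form $\omega=m^{-1}(\theta\wedge\pi^*\xi-\pi^*\beta)$ satisfies $d\omega=m^{-1}\pi^*\zeta$, so
\[\|d\omega\|_2^2\le Cm^{-2N-1}.\]
Let $\tau$ be any closed $3$-form on $M$.
By the Gysin sequence, the class of its fiber integral $\pi_*\tau$ is annihilated by $e$, so $\pi_*\tau$ is exact.
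Since $\pi_*\omega=\xi/m$ is harmonic and the fibers have length $1/m$, we get
\[\|\omega-\tau\|_2^2\ge m\,\|\pi_*(\omega-\tau)\|_2^2\ge c/m.\]
By the variational principle, the smallest eigenvalue on coexact $3$-forms is at most $Cm^{-2N}$.
For large $m$ this is at most $v^N$.
\end{proof}

\end{document}
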